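\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bh}{\mathbf{h}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
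\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Absolute integral closures via the projective line]{Cohen--Macaulayness of absolute integral closures via the projective line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Bhatt's theorem that $R^+/p^nR^+$ is Cohen--Macaulay over $R/p^nR$ for every excellent domain $R$. We deduce it from a statement about the \v{C}ech complex of the projective line by evaluating at infinity. That statement is proved using residues on curves, the divisibility of Jacobians, and the binomial theorem. The argument uses no perfectoid rings, prismatic or \'etale cohomology, or semistable alterations.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $p$ denotes a prime. If $R$ is a domain, then $R^+$ denotes an absolute integral closure of $R$, that is, the ring of all elements integral over $R$ in an algebraically closed field containing $R$.

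\subsection{The main theorem}

Our purpose is to prove the following theorem of Bhatt by classical methods.

\begin{theorem}[{\cite[Theorem 1.1]{BhattCM}}; see \S\ref{sec:excellent}]
\label{thm:main}
For every excellent domain $R$ and every $n \geq 1$, the module $R^+/p^nR^+$ is Cohen--Macaulay over $R/p^nR$.
\end{theorem}

For $R$ local of mixed characteristic $(0,p)$, the theorem says that a system of parameters beginning with a power of $p$ is a regular sequence on $R^+$. In particular, it yields the existence of big Cohen--Macaulay algebras in mixed characteristic, and hence the direct summand theorem (see \cite{HochsterTopics}). Both of these were first proved by Andr\'e \cite{Andre}.

\begin{remark}[Earlier proofs]
When $p=0$ in $R$, Theorem~\ref{thm:main} is due to Hochster and Huneke \cite{HH}; a simpler approach was found by Huneke and Lyubeznik \cite{HL}. In mixed characteristic, Heitmann \cite{Heitmann} proved an almost version in dimension $3$. The only proof of the general case known to us is the one in \cite{BhattCM}, for which \cite[\S 1.7]{Dospinescu} gives context. It obtains an almost version from perverse sheaves and the $p$-adic Riemann--Hilbert functor of Bhatt and Lurie (see \cite{BhattNotes}). It then removes the word ``almost'' by an induction on dimension that uses de Jong's alterations, log prismatic cohomology and tilting. Even for the direct summand theorem, the short proofs that we know, such as \cite{Ma}, use perfectoid rings.

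The paper \cite{BhattCM} also proves a global counterpart of Theorem~\ref{thm:main}, namely Kodaira vanishing up to finite covers. We do not treat that result here.
\end{remark}

\subsection{One variable at a time}

We obtain Theorem~\ref{thm:main} from a statement that involves neither dimension nor excellence.

\begin{theorem}[see \S\ref{sec:line}]
\label{thm:variable}
Let $R$ be a noetherian domain, and let $I \subset R$ be an ideal containing a power of $p$. Then the variable $x$ is a nonzerodivisor on $R[x]^+/IR[x]^+$.
\end{theorem}

Applying this to each variable of a polynomial ring $P$ in turn shows that the variables form a regular sequence on $P^+/p^nP^+$. Theorem~\ref{thm:main} then follows from the theorems of Cohen and Popescu, along the lines of \cite[\S 5]{BhattCM}.

\subsection{The ingredients and their origins}

Let $(\bP^1_R)^+$ be the absolute integral closure of $\bP^1_R$, and let $q=p^n$. Our main observation is that Theorem~\ref{thm:variable} follows in a few lines from the equalities
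\begin{equation}
\label{eq:acyclic}
H^0\big((\bP^1_R)^+,\cO/q\cO\big)=R^+/qR^+ \quad \text{and} \quad H^1\big((\bP^1_R)^+,\cO/q\cO\big)=0.
\end{equation}
Indeed, an $x$-torsion element of $R[x]^+/IR[x]^+$ extends by zero to a section of $\cO/I\cO$ on the whole line. By \eqref{eq:acyclic} and the right exactness of the tensor product, this section is a constant. The constant is $0$ because the section vanishes at infinity. This use of the section at infinity is modelled on Gabber's method for Gersten-type conjectures \cite{Gabber,CHK}.

In mixed characteristic, \eqref{eq:acyclic} is a consequence of \cite[Theorem 1.11]{BhattCM}, whose proof rests on the Riemann--Hilbert functor. We do not use that theorem, or any other result of \cite{BhattCM}. Most of this paper is a direct proof of \eqref{eq:acyclic}, in the \v{C}ech form given in Proposition~\ref{prop:cech}. It has two ingredients.

\begin{enumerate}
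\item \emph{Residues.} A bound on sums of residues (Lemma~\ref{lem:residue}) shows that evaluating a class in $H^0(\cO/q\cO)$ or $H^1(\cO)$ at the points of a curve respects linear equivalence. Since Jacobians are divisible, this gives the first half of \eqref{eq:acyclic}. It also shows that classes in $H^1(\cO)$ become $p$-divisible on a Riemann--Zariski space. The pattern of argument is that of Suslin's rigidity theorem \cite{Suslin}. The use of Jacobians to divide coherent cohomology by $p$ comes from Bhatt's paper \cite{BhattDiv}, which proves such divisibility after an alteration, by means of families of semistable curves.

\item \emph{Binomial coefficients.} To return from the Riemann--Zariski space to finite covers, we must control the $p$-power torsion in $H^1(\cO)$; over bases of higher dimension, torsion was left open in \cite{BhattDiv}. We show that this torsion is killed by $p$ (Proposition~\ref{prop:torsion}). The main step splits a torsion class in $H^1$ of an ample line bundle by an explicit monic equation (Lemma~\ref{lem:ample}). Here the divisibility of $\binom{d}{j}$, for small $j$ and very divisible $d$, replaces the Frobenius, as it does in work of Heitmann \cite{Heitmann} and Witaszek \cite{Witaszek}.
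\end{enumerate}

\subsection{Conventions}
\label{ss:conventions}

\emph{Regular sequences and Cohen--Macaulay modules:} Our definitions agree with those of \cite{BhattCM}. A sequence $x_1,\dots,x_d$ is regular on a module $N$ if each $x_k$ acts injectively on $N/(x_1,\dots,x_{k-1})N$. A module $N$ over a noetherian ring $A$ is Cohen--Macaulay if, for each prime $\fp$ of $A$, we have $N_\fp \neq \fp N_\fp$ and all systems of parameters of $A_\fp$ are regular on $N_\fp$. We abbreviate $N/qN$ to $N/q$; nothing in this paper is derived.

\emph{Absolutely integrally closed domains:} These are the domains $D$ with $D=D^+$, or equivalently those over which every monic polynomial splits into linear factors. The property passes to localizations and to quotients by primes, and a local domain with this property is henselian. We often use the following extension principle.
\begin{itemize}
\item[(E)] If $B \to T$ is integral and surjective on spectra, then every map from $B$ to an absolutely integrally closed domain $D$ extends to $T$.
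\end{itemize}
To see this, choose a prime of $T \otimes_B D$ lying over the zero ideal of $D$. The quotient is a domain integral over $D$, so it equals $D$.

\section{Residues on curves}
\label{sec:residues}

In this section we bound a sum of residues over an open unit disc (Lemma~\ref{lem:residue}), and deduce that global functions modulo an integer take a single value (Lemma~\ref{lem:rigid}).

\begin{notation}
Let $W$ be a valuation ring with maximal ideal $\fm$, whose fraction field $\kappa$ is algebraically closed of characteristic $0$. We use three facts about a smooth projective connected curve $C/\kappa$. First, the residues of a rational $1$-form on $C$ add up to $0$. Second, for $x \in \kappa(C)$ nonconstant, $g \in \kappa(C)$ and $a \in \kappa$, we have
\[ \sum_{x(y)=a} \Res_y(g\,dx)=\Res_a\big(\Tr_{\kappa(C)/\kappa(x)}(g)\,dx\big). \]
For both, see \cite[Chapter II]{Serre}. Third, the group $\Pic^0(C)$ of divisor classes of degree $0$ is divisible, as it is the group of $\kappa$-points of an abelian variety \cite[\S 6]{Mumford}.
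\end{notation}

\begin{lemma}[Integrality of residues]
\label{lem:residue}
Let $C/\kappa$ be a smooth projective connected curve, let $x \in \kappa(C)$ be nonconstant, and let $h \in \kappa(C)$ be integral over $W[x,x^{-1}]$. Then for every $f \in \kappa(C)^*$,
\[ \sum_{y \in C(\kappa),\ x(y) \in \fm} \Res_y\Big(h\,\frac{df}{f}\Big) \in W. \]
\end{lemma}

\begin{proof}
Let $G$ be the localization of $W[x]$ at the prime $\fm W[x]$. Every element of $\kappa(x)^*$ is the product of an element of $\kappa^*$ and a unit of $G$, so $G$ is a valuation ring of $\kappa(x)$. It contains $x^{-1}$, and it is stable under the derivation $d/dx$, which we denote by a prime. Put $L=\kappa(C)$ and $\phi=\Tr_{L/\kappa(x)}(hf'/f)$. The sum in the lemma equals $\sum_{a \in \fm}\Res_a(\phi\,dx)$.

\emph{Step 1: $\phi$ lies in $G$.} Take a $\kappa(x)$-basis of $L$, and consider the $G[h]$-submodule of $L$ that it generates. This is a finitely generated torsionfree $G$-module, so it is free, and any $G$-basis of it is a $\kappa(x)$-basis of $L$. In such a basis, multiplication by $h$ and by $f$ are given by commuting matrices $H \in \mathrm{M}_r(G)$ and $F \in \mathrm{GL}_r(\kappa(x))$. Since they commute,
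\begin{equation}
\label{eq:trace}
\tr(HF^{-1}XF)=\tr(HX) \quad \text{for all } X \in \mathrm{M}_r(\kappa(x)).
\end{equation}
The derivation of $L$ acts on coordinate vectors by $v \mapsto v'+Nv$ for some matrix $N$. Its commutator with multiplication by $f$ is multiplication by $f'$, which therefore has matrix $F'+NF-FN$. By \eqref{eq:trace}, we get $\phi=\tr(HF^{-1}F')$.

Row and column operations over the valuation ring $G$ give $F=UDV$, with $U,V \in \mathrm{GL}_r(G)$ and $D$ diagonal. After absorbing units into $U$, we may assume that $D$ has entries in $\kappa$. Then $D'=0$, so $F'=U'U^{-1}F+FV^{-1}V'$. A second application of \eqref{eq:trace} gives
\[ \phi=\tr(HU'U^{-1})+\tr(HV^{-1}V') \in G. \]

\emph{Step 2: the residues of an element of $G$.} By factoring its denominator, write $\phi=P/(Q_1Q_2)$, where $P \in W[x]$, the polynomial $Q_1$ is a product of $e$ factors $x-a$ with $a \in \fm$, and $Q_2$ is a product of factors $1-bx$ with $b \in W$. Note that $Q_2$ has no zero in $\fm$, so we may assume $e>0$. The ring $W[x]/(Q_1)$ is local with $x$ in its maximal ideal, so $Q_2$ is a unit in it. Hence $P=P_1Q_2+P_2Q_1$ with $P_1,P_2 \in W[x]$ and $\deg P_1<e$, and
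\[ \phi=P_1/Q_1+P_2/Q_2. \]
The second term has no pole in $\fm$, and all poles of the first term lie in $\fm$. Thus $\sum_{a \in \fm}\Res_a(\phi\,dx)$ is the coefficient of $x^{e-1}$ in $P_1$, which belongs to $W$.
\end{proof}

\begin{lemma}[Rigidity of functions modulo $q$]
\label{lem:rigid}
Let $Z \subset \bP^N_W$ be a closed subscheme whose generic fibre $Z_\kappa$ is connected. Let $q \geq 1$ be an integer and let $s \in H^0(Z,\cO_Z/q)$. Then the value $s(y) \in W/q$ is the same for all $y \in Z(W)=Z(\kappa)$.
\end{lemma}

\begin{proof}
Two distinct points of an irreducible variety lie on an irreducible curve \cite[\S 6]{Mumford}, so any two points of $Z(\kappa)$ are joined by a chain of integral curves in $Z_\kappa$. We may therefore assume that $Z$ is the schematic closure of an integral curve in $\bP^N_\kappa$.

The graded pieces of the homogeneous coordinate ring of $Z$ are then finitely generated and torsionfree over $W$, hence free. So the special fibre has the same Hilbert polynomial as $Z_\kappa$, and has dimension $1$. As $W/\fm$ is infinite, there are linear forms $\ell_0,\ell_1$ over $W$ with no common zero on the special fibre. By Nakayama's lemma, the ideal $(\ell_0,\ell_1)$ of the coordinate ring contains all graded pieces of large degree. Hence $x=\ell_1/\ell_0$ defines a finite map $Z \to \bP^1_W$.

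On the preimages of the two standard charts, $s$ is represented by functions $a$ and $b$, and $a-b=qh$ with $h$ integral over $W[x,x^{-1}]$. Let $C$ be the normalization of $Z_\kappa$. For $y \in C(\kappa)$, the value of $s$ at the image of $y$ is represented by $a(y)$ if $x(y) \in \fm$, and by $b(y)$ otherwise. For $f \in \kappa(C)^*$, the sum $\sum_y \ord_y(f)s(y)$ is therefore represented by
\[ \sum_{x(y) \in \fm}\Res_y\Big(a\frac{df}{f}\Big)+\sum_{x(y) \notin \fm}\Res_y\Big(b\frac{df}{f}\Big) = q\sum_{x(y) \in \fm}\Res_y\Big(h\frac{df}{f}\Big), \]
where the equality is the residue theorem for $b\,df/f$. The right side lies in $qW$ by Lemma~\ref{lem:residue}. So evaluation of $s$ on divisors induces a homomorphism $\Pic^0(C) \to W/q$. Its source is divisible and its target is killed by $q$, so it is zero. Apply this to the difference of two points.
\end{proof}

\section{Torsion on Riemann--Zariski spaces}
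\label{sec:RZ}

The aim of this section is Proposition~\ref{prop:torsion}, which bounds the $p$-power torsion in $H^1(\cO)$ of a space of valuations. Rigidity (Lemma~\ref{lem:constant}) lets us descend a torsion class to a blowup with centre in the locus $p=0$. On such a blowup, $p$ is a section of an ample ideal sheaf, and Lemma~\ref{lem:ample} applies.

\subsection{Valuations and models}

\begin{notation}
\label{not:RZ}
Let $\Omega$ be an algebraically closed field. For a subring $S \subset \Omega$, we form $S^+$ inside $\Omega$, and we write $X(S)$ for the set of valuation rings of $\Omega$ that contain $S$. The subsets $X(S')$, for $S' \subset \Omega$ finitely generated over $S$, are a basis of quasi-compact opens for a spectral topology on $X(S)$. This space is irreducible, with generic point $\Omega$. Let $\cO$ be the subsheaf of the constant sheaf $\Omega$ whose stalk at $W$ is $W$. Then
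\[ H^0(X(S),\cO)=\bigcap_{W \in X(S)}W=S^+. \]

Now let $S$ be noetherian. A \emph{model} over $S$ is an integral projective $S$-scheme $Z$ with a dominant $S$-map $\Spec(\Omega) \to Z$. We use the following standard facts; for the first, see \cite[Chapter VI, \S 17]{ZS} and \cite{Temkin}.
\begin{enumerate}
\item Taking centres of valuations gives a surjection $\pi\colon X(S) \to Z$. These maps identify $(X(S),\cO)$ with the cofiltered limit of all models, as a locally ringed space.
\item Cohomology takes cofiltered limits of spectral spaces along spectral maps to filtered colimits \cite[Tag 0A37]{Stacks}. In particular, every global section of $\cO/q$ on $X(S)$ comes from $H^0(Z,\cO_Z/q)$ for some model $Z$.
\item The sheaf $\cO_Z^+:=\pi_*\cO$ has value $B^+$ on a nonempty affine open $\Spec(B) \subset Z$. It is quasi-coherent and is the filtered union of its coherent $\cO_Z$-subalgebras. The spectra of these subalgebras are models finite over $Z$.
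\item The ring $S_Z:=H^0(Z,\cO_Z) \subset S^+$ is finite over $S$. By Zariski's connectedness theorem \cite[Tag 03H0]{Stacks}, the projective map $Z \to \Spec(S_Z)$ is surjective with geometrically connected fibres.
\end{enumerate}
\end{notation}

In the remainder of \S\ref{sec:RZ}, the field $\Omega$ has characteristic $0$, the subring $S$ is noetherian, and $q$ is a power of $p$. If $W$ is a valuation ring of $\Omega$ in which $p$ is not a unit, we put $\fp_W=\bigcap_k p^kW$. This is the maximal ideal of the valuation ring $W[1/p]$. The quotient $\overline{W}=W/\fp_W$ is a valuation ring whose fraction field $W[1/p]/\fp_W$ is algebraically closed of characteristic $0$, and $\overline{W}/q=W/q$.

\begin{lemma}[Constancy in the presence of a section]
\label{lem:constant}
Let $Z$ be a model over $S$ and let $s \in H^0(Z,\cO_Z/q)$. Let $T$ be a ring with $S^+ \subset T \subset \Omega$, let $\fa \subset T$ be an ideal with $p\fa=\fa$, and let $z\colon\Spec(T/\fa) \to Z$ be a map over $S_Z$. If $c \in T$ represents $s(z)$, then $s=c$ in $H^0(X(T),\cO/q)$.
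\end{lemma}

\begin{proof}
We compare the stalks at $W \in X(T)$. If $p$ is a unit in $W$, then $W/q=0$. Otherwise $\fa \subset \fp_W$, so $z$ gives a $\overline{W}$-point of $Z \otimes_{S_Z}\overline{W}$, at which $s$ has the value $c$. The tautological map $\Spec(W) \to Z$ gives a second $\overline{W}$-point, at which the value of $s$ is its stalk in $W/q$. The generic fibre of $Z \otimes_{S_Z}\overline{W}$ is connected by Notation~\ref{not:RZ}(4), so the two values agree by Lemma~\ref{lem:rigid}.
\end{proof}

\subsection{Bounding the torsion}

\begin{lemma}[Splitting torsion classes of ample line bundles]
\label{lem:ample}
If $\cA$ is an ample line bundle on a model $Z$, then the abelian group $H^1(Z,\cA \otimes \cO_Z^+)$ is torsionfree.
\end{lemma}

\begin{proof}
Take a class killed by an integer $m \geq 1$. After replacing $Z$ by a model finite over it, we may assume that the class comes from some $\alpha \in H^1(Z,\cA)$ with $m\alpha=0$. Let
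\[ 0 \to \cA \to \cE \to \cO_Z \to 0 \]
be the extension defined by $\alpha$. As $m\alpha=0$, there is a section $e \in H^0(Z,\cE)$ that maps to $m$. Locally on $Z$, choose a generator $a$ of $\cA$ and a lift $t \in \cE$ of $1$. Then $e=mt+ca$ for a function $c$, and $\Sym^d\cE$ consists of the forms of degree $d$ in $t$ and $a$.

By Serre vanishing, choose $r \geq 1$ such that $H^1(Z,\cA^{j})=0$ for all $j \geq r$. Put $d=r!\,m^r$, and let $\cF \subset \Sym^d\cE$ be the subsheaf of forms divisible by $a^r$. It is an iterated extension of $\cA^r,\dots,\cA^d$, so $H^1(Z,\cF)=0$. Consider the section $(e/m)^d$ of $(\Sym^d\cE)/\cF$, defined at first only after inverting $m$. Locally it equals
\[ t^d+\sum_{0<j<r}\binom{d}{j}m^{-j}c^ja^jt^{d-j}. \]
For $0<j<r$, the integer $\binom{d}{j}=\frac{d}{j}\binom{d-1}{j-1}$ is divisible by $m^r$. So $(e/m)^d$ is a global section of the vector bundle $(\Sym^d\cE)/\cF$. Lift it to $Q \in H^0(Z,\Sym^d\cE)$. Locally, $Q$ is a form that is monic in $t$.

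The retractions $\rho\colon\cE \to \cA$ are parametrized by a $Z$-scheme which is locally an affine line, with coordinate $\tau$ given by $\rho(t)=\tau a$. The equation $(\Sym^d\rho)(Q)=0$ is monic of degree $d$ in $\tau$, so it defines a closed subscheme $Z'$ that is finite and surjective over $Z$. The extension splits over $Z'$, so $\alpha$ dies in $H^1(Z,\cA \otimes \cO_{Z'})$. Finally, a lift of $\Spec(\Omega) \to Z$ to $Z'$ gives a map of $\cO_Z$-algebras $\cO_{Z'} \to \cO_Z^+$. Hence $\alpha$ dies in $H^1(Z,\cA \otimes \cO_Z^+)$.
\end{proof}

\begin{proposition}[Bounded torsion]
\label{prop:torsion}
Every $p$-power torsion class in $H^1(X(S),\cO)$ is killed by $p$.
\end{proposition}

\begin{proof}
Let $\alpha$ be a class with $q\alpha=0$. Then $\alpha$ is the boundary of a global section $s$ of $\cO/q$, and $s$ comes from some model $Z$. Call a finite subset $G \subset S^+ \smallsetminus \{0\}$ \emph{admissible} if it contains $p^k$ for some $k \geq 1$. For $g \in G$, write $S[G/g]$ for the $S$-algebra generated by the fractions $g'/g$ with $g' \in G$.

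\emph{Step 1: each $W \in X(S)$ has a neighbourhood $X(S[G/g])$, with $G$ admissible and $g \in G$, on which $\alpha$ vanishes.} If $p$ is a unit in $W$, take $G=\{1,p\}$ and $g=p$; the sheaf $\cO/q$ is zero on $X(S[1/p])$. Otherwise, put
\[ \fq=\fp_W \cap S^+, \qquad T=(S^+)_\fq \cap W, \qquad \fa=\fq(S^+)_\fq. \]
The local ring $W[1/p]$ dominates $(S^+)_\fq$. Hence $\fa \subset \fp_W \subset W$, so $\fa$ is an ideal of $T$. We have $p\fa=\fa$ because $p \notin \fq$. The field $\kappa=(S^+)_\fq/\fa$ is algebraically closed, and $T/\fa$ is its intersection with $\overline{W}$ inside $W[1/p]/\fp_W$. So $T/\fa$ is a valuation ring of $\kappa$. Since $Z \to \Spec(S_Z)$ is surjective and proper, $Z$ has a $\kappa$-point over $S_Z$, and this point extends to $T/\fa$. By Lemma~\ref{lem:constant}, the restriction of $s$ to $X(T)$ lifts to a section of $\cO$. Thus $\alpha$ vanishes on $X(T)$.

Any finitely many elements of $T$ have a common denominator $g \in S^+ \smallsetminus \fq$. As $g \notin \fp_W$, we have $p^k/g \in T$ for $k \gg 0$. So $T$ is the filtered union of its subrings of the form $S[G/g]$ with $G$ admissible, and $X(T)$ is the cofiltered intersection of the corresponding opens. By Notation~\ref{not:RZ}(2), $\alpha$ vanishes on one of these opens. That open contains $W$ because $T \subset W$.

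\emph{Step 2: descent to a blowup.} By quasi-compactness, $X(S)$ is covered by finitely many opens $U_i=X(S[G_i/g_i])$ as in Step 1. Let $G$ be the set of products with one factor from each $G_i$. It contains $p^k$ for some $k \geq 1$. Choose a $k$-th root in $S^+$ of each element of $G$, choosing $p$ as the root of $p^k$, and let $F$ be the set of these roots. Adjoining $F$ and all the $G_i$ to $S$ changes neither $X(S)$ nor the $U_i$, so we may assume that they lie in $S$.

Let $Y \to \Spec(S)$ be the blowup of the ideal generated by $F$. It is a model, and $\cA=F\cO_Y$ is an ample invertible ideal containing $p$. Locally $\cA$ is generated by one element of $F$, so
\[ \cA^k=G\cO_Y=\prod_i G_i\cO_Y. \]
It follows that each ideal $G_i\cO_Y$ is invertible. Hence $U_i$ is the preimage under $\pi\colon X(S) \to Y$ of the open $Y_i \subset Y$ on which $g_i$ generates $G_i\cO_Y$. The $Y_i$ cover $Y$ since $\pi$ is surjective. So $\alpha$ maps to zero in $H^0(Y,R^1\pi_*\cO)$, and by the Leray spectral sequence it comes from $H^1(Y,\cO_Y^+)$.

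As $p \in \cA \subset \cO_Y$, multiplication by $p$ on $H^1(Y,\cO_Y^+)$ factors through $H^1(Y,\cA \otimes \cO_Y^+)$. The latter group is $p$-power torsion, because $Y[1/p]=\Spec(S[1/p])$ is affine. It is therefore zero by Lemma~\ref{lem:ample}, and $p\alpha=0$.
\end{proof}

We apply the proposition in the following form. Call a section of the sheaf $\Omega/\cO$ \emph{constant} if it is the image of an element of $\Omega$.

\begin{corollary}
\label{cor:torsion}
Let $\beta \in H^0(X(S),\Omega/\cO)$. If $p^2\beta$ is constant, then $p\beta$ is constant.
\end{corollary}

\begin{proof}
As $X(S)$ is irreducible, the constant sections form the kernel of the boundary map $H^0(X(S),\Omega/\cO) \to H^1(X(S),\cO)$. Apply Proposition~\ref{prop:torsion} to the image of $\beta$.
\end{proof}

\section{The projective line}
\label{sec:line}

We now prove Theorem~\ref{thm:variable}. In \S\ref{ss:reduction} we state the \v{C}ech form of \eqref{eq:acyclic} and deduce the theorem from it. The \v{C}ech statement is proved in \S\ref{ss:char0} and \S\ref{ss:charp}.

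\subsection{Evaluation at infinity}
\label{ss:reduction}

\begin{notation}
Let $R$ be a noetherian domain, and let $\Omega$ be an algebraic closure of the fraction field of $R[x]$. Inside $\Omega$, put
\[ M_0=R[x]^+, \qquad M_\infty=R[x^{-1}]^+, \qquad M=R[x,x^{-1}]^+. \]
Using (E), extend the $R^+$-algebra map $R^+[x^{-1}] \to R^+$ with $x^{-1} \mapsto 0$ to a map $\epsilon\colon M_\infty \to R^+$. We regard $\bP^1_R$, with coordinate $x$, as a model over $R$.
\end{notation}

\begin{proposition}[The \v{C}ech complex modulo $q$]
\label{prop:cech}
Let $q=p^n$ with $n \geq 1$.
\begin{enumerate}
\item If $a \in M_0$ and $b \in M_\infty$ satisfy $a-b \in qM$, then $a-\epsilon(b) \in qM_0$.
\item We have $M=M_0+M_\infty+qM$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:variable}]
Choose $n \geq 1$ with $q=p^n \in I$. Let $u \in M_0$ satisfy $xu \in IM_0$. Then $u \in IM$, since $x$ is a unit in $M$. By Proposition~\ref{prop:cech}(2), there are $a \in IM_0$ and $b \in IM_\infty$ with $(u-a)-b \in qM$. By Proposition~\ref{prop:cech}(1), we have $u-a-\epsilon(b) \in qM_0$. As $\epsilon(b) \in IR^+$ and $q \in I$, it follows that $u \in IM_0$.
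\end{proof}

\subsection{Proof of Proposition~\ref{prop:cech} when $\Omega$ has characteristic $0$}
\label{ss:char0}

\begin{proof}[Proof of (1)]
Choose a model $Z$ finite over $\bP^1_R$ on which $a$, $b$ and $(a-b)/q$ are regular over the opens $x \neq \infty$, $x \neq 0$ and $x \neq 0,\infty$ respectively. Then $a$ and $b$ glue to a section $s \in H^0(Z,\cO_Z/q)$. The map $\epsilon$ gives an $R^+$-point of $Z$, at which $s$ has the value $\epsilon(b)$. This is a point over $H^0(Z,\cO_Z) \subset R^+$, since $\epsilon$ is the identity on $R^+$. Lemma~\ref{lem:constant}, with $T=R^+$ and $\fa=0$, shows that $s=\epsilon(b)$ on $X(R^+)=X(R)$. So $(a-\epsilon(b))/q$ lies in every $W \in X(R[x])$, and hence in $M_0$.
\end{proof}

\begin{proof}[Proof of (2)]
By iteration, it suffices to treat $q=p$. Fix $h \in M$. Let $K$ be the fraction field of $R^+$, which is algebraically closed. Take the smooth projective curve over $K$ with function field $K(x,h)$, and let $C$ be its base change to $\Omega$. We write $\bx,\bh \in \Omega(C)$ for the pullbacks of the rational functions $x,h$, to distinguish them from the scalars $x,h \in \Omega$. Then $\bh$ is integral over $R[\bx,\bx^{-1}]$. The inclusion $K(x,h) \subset \Omega$ defines a point $\xi \in C(\Omega)$ with $\bx(\xi)=x$ and $\bh(\xi)=h$.

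For $y \in C(\Omega)$, and for $W \in X(R)$ with maximal ideal $\fm_W$, define an element of $\Omega/W$ by
\[ \langle y\rangle_W=\begin{cases}\bh(y) & \text{if } \bx(y) \in \fm_W \smallsetminus \{0\},\\ 0 & \text{otherwise.}\end{cases} \]
These elements are the stalks of a section $\langle y\rangle \in H^0(X(R),\Omega/\cO)$. This is clear if $\bx(y) \in \{0,\infty\}$, as they all vanish. Otherwise put $z=\bx(y) \in \Omega^*$. The opens $X(R[z])$ and $X(R[z^{-1}])$ cover $X(R)$. On the second, $\langle y\rangle$ is $0$. On the first, it is the constant $\bh(y)$: this element is integral over $R[z,z^{-1}]$, so it lies in $W$ whenever $z$ is a unit of $W$.

Extend $\langle-\rangle$ additively to divisors. For $f \in \Omega(C)^*$ and $W \in X(R)$, Lemma~\ref{lem:residue} gives
\[ \langle\dv f\rangle_W=-\sum_{\bx(y)=0}\Res_y\Big(\bh\,\frac{df}{f}\Big) \quad \text{in } \Omega/W. \]
The sum on the right is an element of $\Omega$ that does not depend on $W$. So $\langle\dv f\rangle$ is constant.

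Let $o \in C(\Omega)$ be a zero of $\bx$, so that $\langle o\rangle=0$. As $\Pic^0(C)$ is divisible, $\xi-o$ is linearly equivalent to $p^2D$ for some divisor $D$. Put $\beta=\langle D\rangle$. Then $p^2\beta=\langle\xi\rangle+c$ for some $c \in \Omega$; that is,
\[ p^2\beta=h+c \ \text{ on } X(R[x]) \qquad \text{and} \qquad p^2\beta=c \ \text{ on } X(R[x^{-1}]). \]
Apply Corollary~\ref{cor:torsion} to $S=R[x]$ and to $S=R[x^{-1}]$. We obtain $b_0,b_\infty \in \Omega$ such that $p\beta=b_0$ on the first open and $p\beta=b_\infty$ on the second. Comparing these formulas on each open, and on their intersection $X(R[x,x^{-1}])$, gives
\[ h+c-pb_0 \in M_0, \qquad pb_\infty-c \in M_\infty, \qquad b_0-b_\infty \in M. \]
Therefore
\[ h=(h+c-pb_0)+(pb_\infty-c)+p(b_0-b_\infty) \in M_0+M_\infty+pM. \qedhere \]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cech} in positive characteristic}
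\label{ss:charp}

If $\Omega$ has prime characteristic different from $p$, then $q$ is a unit and there is nothing to prove. In characteristic $p$ we have $q=0$, and we use the argument of the equational lemma from \cite{HH,HL}.

\begin{proof}
In (1), the element $a=b$ lies in $M_0 \cap M_\infty=H^0(X(R),\cO)=R^+$, so $\epsilon(b)=a$.

For (2), let $h \in M$. Choose a model $Z$ finite over $\bP^1_R$ on which $h$ is regular over the open $x \neq 0,\infty$. The powers $h^{p^i}$ define \v{C}ech classes in the noetherian $R$-module $H^1(Z,\cO_Z)$, so one of these classes is an $R$-linear combination of the preceding ones. Thus $P(h)=a+b$ for some $a \in M_0$, $b \in M_\infty$ and some monic additive polynomial $P$ over $R$. Choose $a' \in M_0$ and $b' \in M_\infty$ with $P(a')=a$ and $P(b')=b$. Then $h-a'-b'$ is a root of $P$, so it lies in $R^+ \subset M_0$.
\end{proof}

\section{From polynomial rings to excellent rings}
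\label{sec:excellent}

It remains to deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:variable}. The strategy is that of \cite[\S 5]{BhattCM}, although we work with a single relation instead of local cohomology. We give the deduction first, and then prove the lemmas on power series rings and completions that it needs. Throughout, $q=p^n$ with $n \geq 1$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Absolute integral closures commute with localization, so we may assume that $(R,\fm)$ is local with $p \in \fm$. We have $R^+ \neq \fm R^+$ by lying over. Let $x_1,\dots,x_d \in R$ lift a system of parameters of $R/q$. Then $p,x_1,\dots,x_d$ is a system of parameters of $R$ if $p \neq 0$ in $R$, and $x_1,\dots,x_d$ is one otherwise. Put $I=(q,x_1,\dots,x_{k-1})$, and let $u \in R^+$ satisfy $x_ku \in IR^+$. We must show that $u \in IR^+$, and it suffices to show that $u \in I(R^+)_\fn$ for each maximal ideal $\fn$ of $R^+$.

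By excellence, there is a finite normal $R$-subalgebra $R' \subset R^+$ with $u \in R'$ and $x_ku \in IR'$. Let $S$ be the localization of $R'$ at $\fn \cap R'$. It is an excellent normal local domain, so its completion $\widehat{S}$ is a normal domain. As $R$ is universally catenary, the dimension formula \cite[Theorem 15.6]{Matsumura} gives $\dim S=\dim R$. Our system of parameters of $R$ is thus also one of $\widehat{S}$.

By Cohen's structure theory \cite[\S\S 28--29]{Matsumura}, there is a finite injective map
\[ A=V[[t_1,\dots,t_d]] \to \widehat{S}, \qquad t_i \mapsto x_i, \]
where $V$ is a coefficient field if $p=0$ in $R$, and a complete DVR with uniformizer $p$ otherwise. Then $(\widehat{S})^+$ is an absolute integral closure of $A$, so $u \in I(\widehat{S})^+$ by Lemma~\ref{lem:power}. Lemma~\ref{lem:completion} now gives $u \in IS^+ \subset I(R^+)_\fn$.
\end{proof}

Both lemmas quoted above rest on Popescu's theorem \cite[Tag 07GC]{Stacks}: if $P \to A$ is a regular map of noetherian rings, then $A$ is a filtered colimit of smooth $P$-algebras. Together with the limit theorems in \cite[8.8.2, 8.10.5]{EGA}, it gives the following.
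\begin{itemize}
\item[(P)] Let $P \to A$ be a regular map of noetherian rings, and let $A \subset T$ be a finite extension. Then there are a factorization $P \to B \to A$ with $B$ smooth over $P$, and a finite map $B \to T_B$ that is surjective on spectra, such that $T=T_B \otimes_B A$. We may arrange that any given finite collection of elements of $T$, and of polynomial relations over $P$ among them, lifts to $T_B$.
\end{itemize}
We first extend Theorem~\ref{thm:variable} to smooth algebras.

\begin{lemma}[Smooth algebras]
\label{lem:smooth}
Let $V$ be a noetherian domain, and let $B$ be a domain that is smooth over $V[t_1,\dots,t_d]$. Then $t_1,\dots,t_d$ is regular on $B^+/q$.
\end{lemma}

\begin{proof}
The claim is local on $\Spec(B)$, so we may assume that $B$ is \'etale over $P=V[t_1,\dots,t_e]$ for some $e \geq d$. By Zariski's main theorem, $\Spec(B)$ is open in the spectrum of a finite $P$-subalgebra $P' \subset B$. After localizing again, we have $B=P'[1/g]$ for some $g \in P'$, so $B^+=P^+[1/g]$. It therefore suffices to treat $B=P$. In that case, for each $k$, apply Theorem~\ref{thm:variable} with $R=V[t_i : i \neq k]$, with $x=t_k$, and with $I=(q,t_1,\dots,t_{k-1})$.
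\end{proof}

\begin{lemma}[Power series rings]
\label{lem:power}
Let $V$ be a field or a complete DVR, and let $A=V[[t_1,\dots,t_d]]$. Then $t_1,\dots,t_d$ is regular on $A^+/q$.
\end{lemma}

\begin{proof}
Put $P=V[t_1,\dots,t_d]$ and $I=(q,t_1,\dots,t_{k-1}) \subset P$. Let $u \in A^+$ satisfy $t_ku \in IA^+$, and choose a finite $A$-subalgebra $T \subset A^+$ with $u \in T$ and $t_ku \in IT$. The map $P \to A$ is regular since $P$ is excellent. So (P) gives $B \to T_B$ and a lift $u_B \in T_B$ of $u$ with $t_ku_B \in IT_B$. The ring $B$ is regular, hence a finite product of domains. Keeping only the factor through which $B \to A$ passes, we may assume that $B$ is a domain.

By (E), there are $B$-algebra maps $T_B \to B^+ \to A^+$. By Lemma~\ref{lem:smooth}, the first sends $u_B$ into $IB^+$. The composite therefore induces an $A$-algebra map $\sigma\colon T=T_B \otimes_B A \to A^+$ with $\sigma(u) \in IA^+$.

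The map $\sigma$ need not be the inclusion. However, by (E) it extends to an $A$-algebra endomorphism of $A^+$, and any such endomorphism is an automorphism. Indeed, its kernel is a prime lying over the zero ideal of $A$, hence is zero; and its image is an absolutely integrally closed domain over which $A^+$ is integral, hence is $A^+$. This automorphism preserves $IA^+$, so $u \in IA^+$.
\end{proof}

\begin{lemma}[Descent from the completion]
\label{lem:completion}
Let $S$ be an excellent normal local domain and let $I \subset S$ be an ideal. If $u \in S$ lies in $I(\widehat{S})^+$, then it lies in $IS^+$.
\end{lemma}

\begin{proof}
We have $u \in IT$ for some finite extension $\widehat{S} \subset T$. Applying (P) to the regular map $S \to \widehat{S}$ gives $B \to T_B$ with $u \in IT_B$. Let $D$ be the localization of $S^+$ at a maximal ideal. The map $B \to \widehat{S}$ induces an $S$-algebra map from $B$ to the residue field of $S$, and hence to that of $D$. Since $B$ is smooth over $S$ and $D$ is henselian, this lifts to an $S$-algebra map $B \to D$ \cite[18.5.17]{EGA}. The lift extends to $T_B$ by (E), so $u \in ID$. This holds at every maximal ideal of $S^+$, so $u \in IS^+$.
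\end{proof}

\end{document}
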